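\documentclass[letterpaper, 11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\CC}{\mathbb C}\nc{\RR}{\mathbb R}\nc{\ZZ}{\mathbb Z}
\nc{\JJ}{\mathcal J}\nc{\XX}{\mathcal X}\nc{\Ss}{\mathcal S}\nc{\Aa}{\mathcal A}
\nc{\del}{\partial}\nc{\delbar}{\overline{\partial}}\nc{\eps}{\epsilon}
\nc{\osc}{\mathrm{osc}}\nc{\ad}{\mathrm{ad}}\nc{\id}{\mathrm{id}}
\nc{\IP}[1]{\langle #1\rangle}\nc{\ba}{\overline}

\title{\bf The generalized Darboux theorem with optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
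\begin{document}
\maketitle

\begin{abstract}
We show that an integrable generalized complex structure which is only
Dini continuous is equivalent, near every point, to the product of a
symplectic and a holomorphic Poisson structure. The equivalence has the
same H\"older, smooth or analytic regularity as the structure itself, and
no weaker modulus of continuity suffices for a $C^1$ chart. We also prove
that every generalized complex manifold has a real analytic structure,
unique up to isomorphism.
\end{abstract}

\tableofcontents

\section*{Introduction}

The generalized Darboux theorem of Gualtieri~\cite{Gu} identifies a
generalized complex manifold, wherever its type is locally constant, with
the product of a symplectic and a complex vector space. Abouzaid and
Boyarchenko~\cite{AB} split off the symplectic factor at an arbitrary
point. Bailey~\cite{Ba} proved that the remaining factor is a holomorphic
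Poisson structure, and Bailey and Gualtieri~\cite{BG} showed that its germ
is unique. These are theorems about smooth structures. The last two rest
on a Nash--Moser iteration, as does the neighbourhood theorem
of~\cite{BCL}. Bailey remarks that his argument carries over to finite
smoothness, but it loses derivatives, and he expresses the hope for an
easier proof.

More is known in the two extremal cases. A complex structure of H\"older
class $C^s$ has holomorphic coordinates of class $C^{s+1}$, by
Nijenhuis--Woolf~\cite{NW} and Malgrange~\cite{Ma} for $s>1$, and by
Hill--Taylor~\cite{HT} for $s>\tfrac12$. Darboux charts with the same gain
were found by Bandyopadhyay and Dacorogna~\cite{BD}. Kutzschebauch and
Loose~\cite{KL} proved that a symplectic manifold has an essentially
unique real analytic structure.

We prove all of these statements for generalized complex structures, with
no hypothesis on the type and over the whole range of regularity. If $\JJ$
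is of class $C^s$, for any $0<s\leq\infty$ or $s=\omega$, then it is put in
normal form by a diffeomorphism of class $C^{s+1}$ and a $B$-field of class
$C^s$. If $\JJ$ is only Dini continuous, a $C^1$ diffeomorphism and a
continuous $B$-field suffice, and this fails for every weaker concave
modulus of continuity. To our knowledge the range $s\le\tfrac12$ and the
Dini endpoint are new even for complex structures.

We begin, in part~\ref{rough}, with the meaning of integrability. The
Courant bracket is not defined on $C^s$ sections when $s\leq\frac12$, but
the pure spinor equation $d\rho=v\cdot\rho$ of~\cite{Gu} still makes
sense. It agrees with Courant involutivity for $s>\frac12$, and we shall
see that it characterizes the limits of smooth generalized complex
structures.

In part~\ref{analytic}, we treat real analytic structures. After
complexification, the normal form follows from the splitting theorem for
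Dirac structures and a Moser argument.

In part~\ref{gauge}, we reduce the general case to the analytic one. The
strategy is that of Malgrange's proof~\cite{Ma} of the
Newlander--Nirenberg theorem, with Kuranishi's condition $d_L^*\eps=0$, as
used in~\cite[\S5]{Gu}, for the gauge. Both the gauge condition and the
spinor equation can be written in divergence form, and this is what allows
us to pass below the exponent $\frac12$.

In part~\ref{darboux}, we obtain the main result, Theorem~\ref{main}, and
show that it is optimal. For smooth structures this gives a proof of
Bailey's theorem without Nash--Moser iteration.

Finally, in part~\ref{global}, we show that the local charts can be chosen
to have analytic transition maps. Every generalized complex manifold,
compact or not, is therefore isomorphic to a real analytic one, which is
unique up to analytic isomorphism (Theorem~\ref{anal}). The same argument
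extends the uniqueness theorem of~\cite{BG} to rough equivalences.

\section{Rough generalized complex structures}\label{rough}

Let $E$ be a smooth exact Courant algebroid over a manifold $M$ of
dimension $m=2n$. Locally $E$ has \emph{flat} splittings, which identify it
with $T\oplus T^*$, equipped with the pairing
$\IP{X+\xi,Y+\eta}=\frac12(\xi(Y)+\eta(X))$ and the bracket
\[
[X+\xi,Y+\eta]=[X,Y]+\mathcal L_X\eta-i_Yd\xi .
\]
We follow the conventions of~\cite{Gu}. In particular $\pi$ is the anchor,
$L$ is the $+i$-eigenbundle of $\JJ$, and $P=\pi\circ\JJ|_{T^*}$ is its
Poisson tensor. We write $C^s$ for the H\"older--Zygmund classes. When we
speak of the analytic class $C^\omega$, we assume that $M$ and $E$ are
analytic.

\subsection{Function spaces}

For a continuous function $f$ on the torus $\RR^m/\ZZ^m$ and $0\leq t<1$,
put
\begin{gather*}
\osc_f(r)=\sup_x\,\inf_c\Big(\frac1{|B_r|}\int_{B_r(x)}|f-c|^2\Big)^{1/2},\\
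\|f\|_t=\sup|f|+\int_0^1\osc_f(r)\,\frac{dr}{r^{1+t}} .
\end{gather*}
Let $\XX_t$ be the space where this norm is finite, and let
$\XX_t^1=\{f: f,\nabla f\in\XX_t\}$. Then $\XX_t\subset\XX_0$, and $\XX_t$
contains $C^s$ for $s>t$. The space $\XX_0$ contains all \emph{Dini
continuous} functions, i.e.\ those with a modulus of continuity $\kappa$
such that $\int_0^1\kappa(r)\,dr/r<\infty$.

Fix a smooth function $\chi$ equal to $1$ on $B_1(0)$ and supported in
$B_2(0)$, and put $\chi_r(x)=\chi(x/r)$. The following facts are of a
classical kind~\cite{Pe,Sp}; we prove them in the Appendix.

\begin{prop}\label{spaces}
\begin{enumerate}
\item[(i)] $\XX_t$ is a Banach algebra, contained in $C^t$ if $t>0$. It is
preserved by composition with Lipschitz functions on the left and with
bi-Lipschitz maps on the right, with bounds depending on the Lipschitz
constants. Translations are isometric and strongly continuous, and smooth
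functions are dense.
\item[(ii)] For $f\in\XX_t$, we have $\|\chi_r(f-f(0))\|_t\to0$ as $r\to0$.
\item[(iii)] A Fourier multiplier which is smooth away from the origin and
homogeneous of degree $0$ is bounded on $\XX_t$. One of degree $-1$ maps
$\XX_t$ to $\XX_t^1$.
\end{enumerate}
\end{prop}

Multipliers are always taken to vanish on constants. By (i), the dual
$\XX_t^*$ is a space of distributions and a module over $\XX_t$, and it
contains all measures. Using cutoff functions, we speak of sections of
class $\XX_t$ or $\XX_t^*$ over any manifold.

Write $\delta_hf=f(\cdot+h)-f$. If $f,g\in\XX_t$ have first derivatives in
$\XX_t^*$, then the Leibniz rule
\begin{equation}\label{leibniz}
\del_j(fg)=f\del_jg+g\del_jf
\end{equation}
holds. Indeed, $\delta_h(fg)=f(\cdot+h)\delta_hg+g\delta_hf$, the
difference quotients of $f$ and $g$ converge weakly in $\XX_t^*$, and
$f(\cdot+h)\to f$ in $\XX_t$.

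\begin{defn}
Let $\Ss$ be one of the classes $\XX_t$, $C^s$. A \emph{Courant isomorphism
of class $\Ss$} is a bundle map which, in local coordinates and flat
splittings, has the form $\varphi_*e^B$. Here $\varphi$ is a $C^1$
diffeomorphism, $B$ is a real 2-form which is closed as a distribution,
and both $D\varphi$ and $B$ are of class $\Ss$.
\end{defn}

These maps are closed under composition and inversion. For $\Ss=C^s$, the
diffeomorphism $\varphi$ is of class $C^{s+1}$.

\subsection{Integrability}

Let $K\subset\wedge^\bullet T^*\otimes\CC$ be the pure spinor line
annihilated by $L$. A smooth generalized almost complex structure is
integrable exactly when local generators of $K$ satisfy $d\rho=v\cdot\rho$
for some section $v$~\cite[\S2.4]{Gu}. We impose the same equation,
allowing $v$ to be a distribution.

\begin{defn}\label{integrable}
A generalized almost complex structure $\JJ$ is \emph{integrable} when,
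near each point and for some exponent $t\in[0,1)$, there are a generator
$\rho$ of $K$ of class $\XX_t$ and a section $v$ of
$(T\oplus T^*)\otimes\CC$ of class $\XX_t^*$ such that
\begin{equation}\label{spinor}
d\rho=v\cdot\rho .
\end{equation}
\end{defn}

\begin{example}
A Dini continuous nondegenerate 2-form $\omega$ which is closed as a
distribution defines an integrable structure, with $\rho=e^{i\omega}$ and
$v=0$. So does a Dini continuous, closed, decomposable complex $n$-form
$\Omega$ with $\Omega\wedge\ba\Omega\neq0$.
\end{example}

\begin{prop}\label{invariance}
Integrability with exponent $t$ is preserved by Courant isomorphisms of
class $\XX_t$.
\end{prop}
\begin{proof}
The inverse of $\varphi_*e^B$ acts on spinors by
$\rho\mapsto e^B\wedge\varphi^*\rho$. This operator preserves $\XX_t$,
intertwines the Clifford actions, and extends by transposition to a weakly
continuous operator on forms of class $\XX_t^*$. It commutes with $d$ on
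smooth forms, as one sees by mollifying $\varphi$ and $B$. If $\rho$
satisfies~\eqref{spinor}, then its mollifications converge to $\rho$ in
$\XX_t$, and their exterior derivatives converge weakly in $\XX_t^*$.
Hence $d(e^B\varphi^*\rho)=e^B\varphi^*(v\cdot\rho)$, which is an equation
of the form~\eqref{spinor}.
\end{proof}

\subsection{The Maurer--Cartan equation}

Let $L_0$ define a constant generalized complex structure on $\RR^m$, with
constant pure spinor $\rho_0$. Identify $\ba L_0$ with $L_0^*$ using
$2\IP{\cdot,\cdot}$, and identify complex forms with
$\wedge^\bullet\ba L_0$ through the Clifford action on $\rho_0$. Write
$dx^j=\ell^j+\ba\ell{}^j$ with $\ell^j\in L_0$, and let $\iota_j$ be
contraction with $\ell^j$. Then $d=\delbar+\del$, where
\[
\delbar=\sum_j\ba\ell{}^j\wedge\del_j,\qquad \del=\sum_j\iota_j\del_j ,
\]
and $\delbar$ is the Lie algebroid differential of $L_0$. Choose a
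Hermitian metric on $\ba L_0$. The Laplacian
$\Delta=\delbar\,\delbar^*+\delbar^*\delbar$ has the scalar symbol
$|\sum\zeta_j\ba\ell{}^j|^2$, which is positive for real $\zeta\neq0$. In
particular $(\delbar,\delbar^*)$ has injective symbol.

A structure near $L_0$ is a graph $L_\eps=\{e+i_e\eps: e\in L_0\}$, where
$\eps$ takes values in $\wedge^2\ba L_0$, and its pure spinors are
$\rho=Fe^{-\eps}$ for nowhere vanishing functions $F$. Suppose that
$F,\eps$ are of class $\XX_t$ with first derivatives of class $\XX_t^*$.
By~\eqref{leibniz},
\begin{equation}\label{expand}
e^\eps\wedge d\rho=\Big(\delbar F-F\del\eps-\sum_j\del_jF\,\iota_j\eps\Big)
-F\Big(\delbar\eps-\sum_j\iota_j\eps\wedge\del_j\eps\Big),
\end{equation}
where the two terms have degrees $1$ and $3$. Since $L_\eps$ annihilates
$\rho$ and is complementary to $\ba L_0$, we may take $v$
in~\eqref{spinor} to have values in $\ba L_0$. For such $F$ and $\eps$,
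therefore, \eqref{spinor} is solvable for $v$ if and only if
\begin{equation}\label{MC}
\delbar\eps=\sum_j\iota_j\eps\wedge\del_j\eps .
\end{equation}

\begin{prop}\label{courant}
If $\JJ$ is of class $C^s$ with $s>\frac12$, and the Courant tensor
$\IP{[e_1,e_2],e_3}$ vanishes as a distribution on sections of $L$, then
$\JJ$ is integrable.
\end{prop}
\begin{proof}
We may assume $s<1$. Choose $1-s<\tau<t<s$. Then $\eps$ is of class
$\XX_t$. Its derivatives lie in the Sobolev space $H^{-\tau}$, and so in
$\XX_t^*$, because $\XX_t\subset C^t\subset H^\tau$. For smooth $\eps$, the
Courant tensor times $\rho$ is a nonzero constant multiple of
$e_1\cdot e_2\cdot e_3\cdot d\rho$~\cite[\S2.4]{Gu}. On the frame
$e+i_e\eps$, it is therefore a nonzero constant multiple of
$\delbar\eps-\sum\iota_j\eps\wedge\del_j\eps$, by~\eqref{expand}. This is a
polynomial identity in the 1-jet of $\eps$, linear in $\nabla\eps$, so it
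holds in our case as well. Hence~\eqref{MC} holds, and we take $F=1$.
\end{proof}

The same proof applies to the classes $C^r\cap H^{s,p}$, $r+s>1$,
of~\cite{HT}. The converse of the proposition follows from
Theorem~\ref{main}, which provides a solution of~\eqref{spinor} with $F$ of
class $C^s$.

\section{The analytic case}\label{analytic}

\subsection{Complex $B$-fields}

The \emph{flow} of a time-dependent section $v_\tau$ of $E$ is the family
of Courant automorphisms with $F_0=\id$ and
$\dot F_\tau=-\ad(v_\tau)F_\tau$. If $v_\tau=X_\tau+\xi_\tau$ in a flat
splitting, then $F_\tau=\varphi_{\tau*}e^{B_\tau}$, where $\varphi_\tau$ is
the flow of $X_\tau$ and $B_\tau=\int_0^\tau\varphi_s^*d\xi_s\,ds$. We use
the following form of Moser's argument (compare Sti\'enon~\cite{St}),
valid in the real analytic and in the holomorphic category.

\begin{lemma}\label{moser}
Let $L$ be a complex Dirac structure, $\alpha$ a complex 1-form, and
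$L_\tau=e^{\tau d\alpha}L$. If $v_\tau-\alpha$ is a section of $L_\tau$ for
all $\tau$, then the flow of $v_\tau$ carries $L$ to $L_\tau$ wherever it
is defined.
\end{lemma}
\begin{proof}
For a section $e$ of $L$, the section $e_\tau=e^{\tau d\alpha}e$ satisfies
$\dot e_\tau=-[\alpha,e_\tau]$. Hence
\[
\tfrac{d}{d\tau}(F_\tau^{-1}e_\tau)=F_\tau^{-1}[v_\tau-\alpha,e_\tau],
\]
which lies in $F_\tau^{-1}L_\tau$ by involutivity. So the subbundle
$F_\tau^{-1}L_\tau$ does not depend on $\tau$.
\end{proof}

Suppose now that $M$ is real and that $L_\tau\cap\ba L_\tau=0$ for
$0\leq\tau\leq1$. Let $b_\tau$ be the component of $\alpha$ in
$\ba L_\tau$. Then the \emph{real} section
\begin{equation}\label{realv}
v_\tau=b_\tau+\ba b_\tau
\end{equation}
satisfies the hypothesis of the lemma. In this way the action of a complex
exact 2-form is realized by a real Courant automorphism.

\subsection{Holomorphic Dirac structures}

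Let $\Gamma_\sigma$ be the graph of a holomorphic Poisson structure
$\sigma$ on $(\CC^k,0)$. Its pullback by a submersion $z$ is
$z^!\Gamma_\sigma=\{X+z^*\eta: dz(X)=\sigma(\eta)\}$. The next result is
the holomorphic version of the splitting theorem of Blohmann~\cite{Bl} and
of the uniqueness of transverse structures of Dufour--Wade~\cite{DW}.

\begin{prop}\label{split}
Let $L$ be a germ of holomorphic Dirac structure at $0\in\CC^m$, and let
$k$ be the codimension of $\pi(L|_0)$. Then
\[
L=e^\beta z^!\Gamma_\sigma
\]
for a closed holomorphic 2-form $\beta$, a submersion
$z:(\CC^m,0)\to(\CC^k,0)$, and a holomorphic Poisson structure with
$\sigma(0)=0$. The germ of $\sigma$ is determined by $L$ up to isomorphism.
\end{prop}
\begin{proof}
We use induction on $m-k$. If $k=m$, then $L|_0=T^*$, so $L$ is the graph
of a Poisson structure vanishing at $0$. Otherwise $L$ has a section
$X+\xi$ with $X(0)\neq0$, and we choose coordinates with
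$X=\del/\del y^1$. Isotropy gives $\xi(X)=0$. Integrating the coefficients
of $\xi$ in $y^1$, we obtain a 1-form $a$ with $i_Xa=0$ and
$\mathcal L_Xa=\xi$, so that $i_Xda=\xi$. Thus $X$ is a section of
$e^{-da}L$. This Dirac structure is then invariant under the flow of $X$,
and its covector components annihilate $X$. It is therefore pulled back
from a Dirac structure on $\CC^{m-1}$ with the same $k$, to which the
induction applies.

Given two such presentations, let $N$ be a $k$-dimensional submanifold
transverse to $\pi(L|_0)=\ker dz|_0=\ker dz'|_0$. Use $z$ and $z'$ to
regard $\sigma$ and $\sigma'$ as Poisson structures on $N$. Pulling $L$
back to $N$, we find $\Gamma_{\sigma'}=e^{d\alpha}\Gamma_\sigma$, where we
may take $\alpha(0)=0$. For $0\le\tau\le1$, the structure
$e^{\tau d\alpha}\Gamma_\sigma$ equals $T^*$ at the origin, so it is a
graph $\Gamma_{\sigma_\tau}$ nearby. The vector field
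$v_\tau=-\sigma_\tau(\alpha)$ vanishes at $0$ and satisfies the hypothesis
of Lemma~\ref{moser}. Its time-1 flow carries $\sigma$ to $\sigma'$.
\end{proof}

\subsection{The normal form}

Let $\omega_0$ be the standard symplectic form on $\RR^{2n-2k}$, and let
$\sigma$ be a holomorphic Poisson structure near $0\in\CC^k$ with
$\sigma(0)=0$. We denote by $\JJ_{\omega_0}\times\JJ_\sigma$ the structure
near the origin of $\RR^{2n-2k}\times\CC^k$ with $+i$-eigenbundle
\begin{equation}\label{model}
e^{-i\omega_0}\big(T\RR^{2n-2k}\otimes\CC\ \oplus\ T_{0,1}\CC^k\ \oplus\ \Gamma_\sigma\big).
\end{equation}

\begin{theorem}\label{analdar}
A real analytic generalized complex structure is analytically isomorphic,
near a point of type $k$, to some $\JJ_{\omega_0}\times\JJ_\sigma$ near the
origin. The isomorphism class of the germ of $\sigma$ is an invariant of
the analytic germ of $\JJ$.
\end{theorem}
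\begin{proof}
Extend $L$ holomorphically to a neighbourhood of $0$ in $\CC^m$, apply
Proposition~\ref{split}, and restrict to $\RR^m$. The covectors
$dz_1,\dots,dz_k$ lie in $L$ at the origin. Since $L\cap\ba L=0$, they are
independent together with their conjugates. We may therefore complete $z$
to analytic coordinates $(x,z)\in\RR^{2n-2k}\times\CC^k$, and then
$z^!\Gamma_\sigma$ is the bundle in parentheses in~\eqref{model}.

For a complex 2-form $\gamma$, the bundle $e^\gamma z^!\Gamma_\sigma$ is
transverse to its conjugate at the origin if and only if
$\mathrm{Im}\,\gamma(0)$ is nondegenerate on
$V=\ker dz\cap\ker d\ba z$~\cite[\S3.1]{Gu}. This holds for $\gamma=\beta$,
so after a linear change of $x$ we have
$\mathrm{Im}\,\beta(0)|_V=-\omega_0$. Write $\beta+i\omega_0=d\alpha$ with
$\alpha$ analytic and $\alpha(0)=0$, and put
\[
L_\tau=e^{-i\omega_0+\tau d\alpha}z^!\Gamma_\sigma .
\]
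This path runs from~\eqref{model} to $L$. At the origin, the imaginary
part of the exponent restricts to $-\omega_0$ on $V$ for every $\tau$.
Hence $L_\tau\cap\ba L_\tau=0$ near the origin for $0\leq\tau\leq1$. The
section~\eqref{realv} is analytic and vanishes at $0$, so its time-1 flow
is defined near $0$. By Lemma~\ref{moser}, it is the required isomorphism.

Analytic isomorphisms extend holomorphically, so the last assertion
follows from the uniqueness in Proposition~\ref{split}.
\end{proof}

\section{The Kuranishi gauge}\label{gauge}

We keep the constant structure $L_0$ of part~\ref{rough}, now regarded on
the torus.

\subsection{Fixing the gauge}

The structure $L_\eps$ in the following result need not be integrable.

\begin{prop}\label{fix}
For each $t\in[0,1)$ there are $\delta,C>0$ such that, if
$\|\eps\|_t<\delta$, then there is a Courant automorphism
$\Phi=\varphi_*e^B$ of the torus, of class $\XX_t$, with
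\[
\Phi(L_\eps)=L_{\eps'},\qquad \delbar^*\eps'=0,\qquad
\|\eps'\|_t\leq C\|\eps\|_t .
\]
The pair $(D\varphi,B)$ depends continuously on $\eps$ in $\XX_t$.
Moreover $\Phi$ is of class $C^s$ on any open set where $\eps$ is, for
$0<s\leq\infty$ or $s=\omega$.
\end{prop}
\begin{proof}
Let $u\in\XX_t^1$ be a small $\ba L_0$-valued function of mean zero. Write
$u+\ba u=Y+\xi$, and put $\varphi=\id+Y$ and $\Phi=\varphi_*e^{d\xi}$. The
action of $\Phi$ on the fibre at $x$ depends only on $Du(x)$. Hence
\[
\eps'\circ\varphi=R(\eps,Du)
\]
for a real analytic function $R$ of finitely many variables, with
$R(0,0)=0$. To first order in $Du$, the map $\Phi$ sends a constant section
$e$ to $e-[u+\ba u,e]$. For constant $e,e'\in L_0$ we have
$2\IP{[u+\ba u,e],e'}=-\delbar u(e,e')$. The linear part of $R$ is
therefore $\eps+\delbar u$.

Let $y=\varphi(x)$ be the new coordinate, and define the function $w$ by
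$w\circ\varphi=\delbar^*u$. We shall solve
\begin{equation}\label{gaugey}
\delbar^*\eps'+\delbar w=0
\end{equation}
in the coordinate $y$. The left side is $\sum_k\del N^k/\del y^k$, where
$N^k=-(\ba\ell{}^k\wedge)^*\eps'+w\,\ba\ell{}^k$. Changing variables in the
weak formulation, \eqref{gaugey} becomes
\begin{equation}\label{gaugex}
\sum_j\del_jG^j(\eps,Du)=0,\qquad
G^j=\det D\varphi\,\sum_k\big((D\varphi)^{-1}\big)^j_k\,N^k\circ\varphi .
\end{equation}
Here $G^j$ is a real analytic function of the values of $\eps$ and $Du$,
vanishing at $(0,0)$. The linearization of~\eqref{gaugex} in $u$ at
$(0,0)$ is $\delbar^*\delbar u+\delbar\,\delbar^*u=\Delta u$.

By Proposition~\ref{spaces} (i) and (iii), the map
\[
(\eps,u)\mapsto\Delta^{-1}\sum_j\del_jG^j(\eps,Du)
\]
is analytic near the origin, with values in the mean zero subspace of
$\XX^1_t$. Its derivative in $u$ at the origin is the identity. The
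implicit function theorem gives a solution $u$ of~\eqref{gaugex},
depending continuously on $\eps$, with $\|Du\|_t\leq C\|\eps\|_t$. For
small $\delta$ the map $\varphi$ is a diffeomorphism, and the bound on
$\eps'$ follows. Applying $\delbar^*$ to~\eqref{gaugey} gives
$\Delta w=0$. Hence $w$ is constant and $\delbar^*\eps'=0$.

For small $\delta$, the system~\eqref{gaugex} is strongly elliptic along
$u$, since its linearization is close to $\Delta$. The last assertion then
follows from the interior regularity result,
Proposition~\ref{classical}.
\end{proof}

\subsection{Analyticity in the gauge}

We need two regularity statements for first order systems. In both,
functions are defined near $0\in\RR^m$. We call constant matrices $a_0^j$
\emph{elliptic} if $\sum\zeta_ja_0^j$ is injective for all real
$\zeta\neq0$.

\begin{lemma}\label{first}
Let $u$ be of class $\XX_t$.
\begin{enumerate}
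\item[(a)] Suppose that $g=\sum\del_jA^j(u)$ is of class $\XX_t^*$, where
the $A^j$ are polynomial and $a_0^j=DA^j(u(0))$ are elliptic. Then
$\nabla u$ is of class $\XX_t^*$ near $0$.
\item[(b)] Suppose that $\nabla u$ is of class $\XX_t^*$ and that
$\sum a^j\del_ju=0$, where the $a^j$ are of class $\XX_t$ and
$a_0^j=a^j(0)$ are elliptic. Then $\nabla u$ is of class $\XX_t$ near $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D_0=\sum a_0^j\del_j$. A left inverse of its symbol defines a
multiplier $Q$ of degree $-1$ such that $w=\int w+QD_0w$ on the torus.
Transposing Proposition~\ref{spaces} (iii), we obtain
\begin{equation}\label{apriori}
\|w\|_{\XX_t^*}\leq C\Big(\|D_0w\|_{(\XX_t^1)^*}+\Big|\int w\,\Big|\Big).
\end{equation}

(a) We have $\delta_hA^j(u)=a_h^j\,\delta_hu$, where
$a^j_h=\int_0^1DA^j(u+\theta\delta_hu)\,d\theta$ converges to $DA^j(u)$ in
$\XX_t$ as $h\to0$. Put $w=\chi_r\delta_hu$ and
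$b_h^j=\chi_{2r}(a_h^j-a_0^j)$. Then
\[
D_0w=-\sum_j\del_j(b_h^jw)+\chi_r\delta_hg
+\sum_j(\del_j\chi_r)\,\delta_hA^j(u).
\]
For $\psi\in\XX^1_t$ we have
$\|\delta_{-h}\psi\|_t\leq|h|\,\|\nabla\psi\|_t$. Moving $\delta_h$ onto
the test function, we see that the last two terms have norm at most
$C_r|h|$ in $(\XX_t^1)^*$. Similarly $|\int w|\leq C_r|h|$.
So~\eqref{apriori} gives
\[
\|w\|_{\XX_t^*}\leq C\sum_j\|b^j_h\|_t\,\|w\|_{\XX_t^*}+C_r|h| .
\]
By Proposition~\ref{spaces} (ii), we may fix $r$ so that
$C\sum\|b_h^j\|_t\leq\frac12$ for all small $h$. As $w$ is continuous, its
norm is finite, and hence $\|w\|_{\XX_t^*}\leq2C_r|h|$. Letting $h\to0$
along the axes, we obtain $\chi_r\nabla u\in\XX_t^*$.

(b) Put $W=\nabla(\chi_ru)\in\XX_t^*$ and $b^j=\chi_{2r}(a^j-a_0^j)$. Then
\[
D_0(\chi_ru)+\sum_j b^jW_j=f,\qquad f=\sum_j(\del_j\chi_r)a^ju\in\XX_t .
\]
Applying the degree $0$ multiplier $\nabla Q$, we get
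\[
W+\nabla Q\sum_jb^jW_j=\nabla Qf .
\]
For small $r$, the operator $W\mapsto\nabla Q\sum b^jW_j$ has norm less
than $1$ on both $\XX_t$ and $\XX_t^*$. The unique solution in $\XX_t^*$ is
thus given by a Neumann series which converges in $\XX_t$.
\end{proof}

\begin{theorem}\label{regularity}
There is $\delta_0>0$, depending only on $L_0$ and its metric, with the
following property. If $L_\eps$ is integrable over an open set on which
$|\eps|<\delta_0$ and $\delbar^*\eps=0$, then $\eps$ is real analytic
there, and satisfies~\eqref{MC}.
\end{theorem}
\begin{proof}
Work near a given point, taken as origin. Let $\rho=Fe^{-\eps}$
satisfy~\eqref{spinor} with exponent $t$, and scale it so that $F(0)=1$.
The components of $d\rho$ of degrees $1$ and $3$, together with the gauge
condition, show that
\[
\delbar F-\del(F\eps),\qquad
-\delbar(F\eps)+\tfrac12\del(F\eps\wedge\eps),\qquad \delbar^*\eps
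\]
are of class $\XX_t^*$. This is a polynomial system in divergence form for
$(F,\eps)$. Its linearization at $(1,0)$ is
\[
(\dot F,\dot\eps)\mapsto
(\delbar\dot F-\del\dot\eps,\ -\delbar\dot\eps,\ \delbar^*\dot\eps),
\]
which has injective symbol. The same is then true at $(1,\eps(0))$ if
$\delta_0$ is small. By Lemma~\ref{first} (a), the derivatives of $F$ and
$\eps$ are of class $\XX_t^*$. Hence~\eqref{expand} is valid, and
$\eps$ satisfies~\eqref{MC}.

Now regard~\eqref{MC} and $\delbar^*\eps=0$ as a linear system for $\eps$
with coefficients of class $\XX_t$. It is elliptic for small $\delta_0$,
so $\eps$ is $C^1$ by Lemma~\ref{first} (b). Finally, $\eps$ is a weak
solution of
\[
\Delta\eps=\delbar^*\sum_j\iota_j\eps\wedge\del_j\eps ,
\]
which is strongly elliptic for small $\delta_0$.
Proposition~\ref{classical} shows that $\eps$ is analytic.
\end{proof}

\section{Local structure: the generalized Darboux theorem}\label{darboux}

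\begin{theorem}[Generalized Darboux theorem]\label{main}
Let $\JJ$ be integrable in the sense of Definition~\ref{integrable}, and
let $p$ be any point, of type $k$. Then there are a holomorphic Poisson
structure $\sigma$ near $0\in\CC^k$, with $\sigma(0)=0$, and a Courant
isomorphism $\varphi_*e^B$ of class $\XX_0$ from a neighbourhood of $p$ to
a neighbourhood of $\varphi(p)=0$ in $\RR^{2n-2k}\times\CC^k$, which takes
$\JJ$ to $\JJ_{\omega_0}\times\JJ_\sigma$.

On any open subset where $\JJ$ is of class $C^s$, with $0<s\leq\infty$ or
$s=\omega$, the diffeomorphism $\varphi$ is of class $C^{s+1}$ and $B$ is
of class $C^s$.
\end{theorem}
\begin{proof}
Choose coordinates centred at $p$ and a flat splitting, analytic if $M$
and $E$ are. Let $L_0$ be the constant structure $L|_p$, and let $t$ be
the exponent of integrability near $p$. Then $L=L_\eps$, where $\eps$ is
of class $\XX_t$ and $\eps(0)=0$.

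By Proposition~\ref{spaces} (ii), $\|\chi_r\eps\|_t$ is as small as we
please for small $r$. Proposition~\ref{fix} gives $\Phi$ with
$\Phi(L_{\chi_r\eps})=L_{\eps'}$, where $\delbar^*\eps'=0$ and
$|\eps'|<\delta_0$. On the image of $B_r(0)$, the structure $L_{\eps'}$ is
integrable by Proposition~\ref{invariance}, and hence analytic by
Theorem~\ref{regularity}. We compose $\Phi$ with the analytic isomorphism
of Theorem~\ref{analdar}. The composite has the regularity of $\Phi$,
which is given by Proposition~\ref{fix}.
\end{proof}

In particular, every integrable structure is integrable with exponent $0$.
We can now describe integrability without reference to spinors.

\begin{corollary}\label{closure}
A generalized almost complex structure of class $\XX_0$ is integrable if
and only if it is locally a limit, in $\XX_0$, of smooth generalized
complex structures.
\end{corollary}
\begin{proof}
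If $\JJ$ is integrable, mollify $\varphi$ and $B$ in Theorem~\ref{main} and
pull back the normal form. The resulting smooth structures converge to
$\JJ$ in $\XX_0$.

Conversely, let $\eps_\nu\to\eps$ in $\XX_0$ near the origin, where
$\eps(0)=0$ and the $L_{\eps_\nu}$ are smooth and integrable. Apply
Proposition~\ref{fix} to $\chi_r\eps_\nu$ and $\chi_r\eps$, with $r$ small
and $\nu$ large. Then $\eps'_\nu\to\eps'$ uniformly, and on a fixed ball
around the image of the origin the $\eps_\nu'$ are analytic solutions
of~\eqref{MC}. For a cutoff function $\psi$ supported in this ball, the
$L^2$ estimate for $(\delbar,\delbar^*)$ gives
\[
\|\nabla(\psi\eps'_\nu)\|_{L^2}\leq
C\sup|\eps_\nu'|\ \|\nabla(\psi\eps'_\nu)\|_{L^2}+C_\psi .
\]
As $\sup|\eps'_\nu|$ is small, the $\nabla\eps_\nu'$ are locally bounded
in $L^2$. Hence $\nabla\eps'$ is locally in $L^2\subset\XX_0^*$,
and~\eqref{MC} passes to the limit. So $L_{\eps'}$ is integrable, and so
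is $L_\eps$ by Proposition~\ref{invariance}.
\end{proof}

\subsection{Optimality}

An isomorphism of class $C^s$ pulls the normal form back to an integrable
structure of class $C^s$. So neither the integrability hypothesis nor the
exponent in Theorem~\ref{main} can be improved. For integer $s$, the
Zygmund classes cannot be replaced by the classical ones, by the examples
of Yao~\cite{Ya}. The familiar radial stretch maps show that the Dini
condition is also sharp.

\begin{example}\label{dini}
Let $\kappa$ be a concave modulus of continuity with
$\int_0^1\kappa(r)\,dr/r=\infty$, scaled so that $\kappa\leq\frac12$ on
$[0,1]$. On the unit disc, put
\[
\rho=dz+\mu\,d\ba z,\qquad
\mu=-\frac{z}{\ba z}\ \frac{\kappa(|z|)}{2-\kappa(|z|)} .
\]
By concavity, $\mu$ has modulus of continuity $O(\kappa)$, and
$|\nabla\mu|\leq C/|z|$. Hence $d\rho=v\cdot\rho$ with
$v=-\del_z\mu\,d\ba z\in L^1$. Mollifying $\mu$, we also see that this
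complex structure is a uniform limit of smooth ones with a common modulus
$O(\kappa)$.

Suppose that it had a normal form near $0$, with $\varphi$ of class $C^1$.
A $B$-field does not change the action of $\JJ$ on $T^*$ in this case, so
$\varphi$ would be a holomorphic coordinate. Now the homeomorphism
\[
w=z\,g(|z|),\qquad g(r)=\exp\int_r^1\kappa(s)\,\frac{ds}{s},
\]
satisfies $w_{\ba z}=\mu w_z$ away from $0$. Therefore $\varphi$ is an
injective holomorphic function of $w$, the singularity at $0$ being
removable. Thus $|\varphi(z)|/|z|$ is comparable to $g(|z|)$, which is
unbounded. This contradicts the differentiability of $\varphi$.
\end{example}

\section{Real analytic structures}\label{global}

In this part $\JJ$ is integrable and of class $\Ss$, where $\Ss$ is either
$\XX_0$ or $C^s$ with $0<s\leq\infty$. A \emph{chart} is a Courant
isomorphism of class $\Ss$ from $E|_U$ to $T\oplus T^*$ over an open subset
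of $\RR^m$. It is specified by a coordinate system together with a flat
splitting.

\begin{defn}
An \emph{analytic atlas} on an open set $W\subset M$ is a family of charts
covering $W$, with analytic transition maps, in each of which $\JJ$ is
analytic.
\end{defn}

We use the following classical results~\cite{Ca,Gr,Hi}. On a real analytic
manifold, the sheaves of analytic differential forms have no higher
cohomology. Analytic functions and forms are dense among those of class
$C^k$, in the fine $C^k$ topology.

\subsection{Extending an atlas}

We first approximate a given chart by one adapted to an atlas.

\begin{lemma}\label{approx}
Let $U$ be the domain of a smooth chart, let $W\subset U$ carry an analytic
atlas, and let $W'$ be open and relatively compact in $W$. Then there are
Courant automorphisms $\Psi$ of $E|_U$ of class $\Ss$, equal to the
identity outside a fixed compact subset of $W$ and arbitrarily close to
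the identity in $\XX_0$, such that the chart composed with $\Psi$ is
analytic on $W'$ with respect to the atlas.
\end{lemma}
\begin{proof}
Regard $W$ as an analytic manifold by means of the atlas. Let $Z_\omega$
and $Z_\Ss$ be the sheaves of closed 2-forms which are analytic,
respectively of class $\Ss$. Write $\Omega^j_{\Ss,l}$ for the $j$-forms
whose derivatives up to order $l$ are of class $\Ss$. The sequence
\[
0\to\RR\to\Omega^0_{\Ss,2}\to\Omega^1_{\Ss,1}\to Z_\Ss\to0
\]
is exact. To see surjectivity, let $B$ be closed near $0$, and let $G$ be
the Green operator of the flat torus. Up to a constant form,
\[
\chi_rB=d(d^*G\chi_rB)+d^*G(d\chi_r\wedge B).
\]
The form $d^*G\chi_rB$ lies in $\Omega^1_{\Ss,1}$, by
Proposition~\ref{spaces} (iii) or the Schauder estimates. The last term is
smooth and closed near $0$, so it has a smooth primitive there.

The two middle sheaves are fine, and their analytic counterparts are
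acyclic. Hence $H^1(W,Z_\omega)\to H^1(W,Z_\Ss)$ is an isomorphism, both
groups being $H^3(W,\RR)$. In each class, closed 2-forms modulo exact ones
give $H^2(W,\RR)$.

Let $x$ and $s$ be the coordinates and the flat splitting of the given
chart. Analytic flat splittings form a torsor over $Z_\omega$, and the
induced torsor over $Z_\Ss$ has the global section $s$. So there is an
analytic flat splitting $s_0$ over $W$. After changing it by a closed
analytic form, we have $s-s_0=d\xi$ with $\xi\in\Omega^1_{\Ss,1}(W)$.

Choose a smooth function $\psi$ with compact support in $W$ and equal to
$1$ on $W'$. Choose analytic $\hat x$ and $\hat\xi$ which are close to $x$
and $\xi$ in $\XX_0^1$ near the support of $\psi$. Then
\[
x+\psi(\hat x-x),\qquad s+d\big(\psi(\hat\xi-\xi)\big)
\]
define a chart of class $\Ss$ on $U$, close to the given one in $\XX_0$.
On $W'$ it is the analytic chart $(\hat x,\,s_0+d\hat\xi)$.
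\end{proof}

\begin{prop}\label{extend}
Given an analytic atlas near a closed subset $Z\subset M$, there is an
analytic atlas on $M$ which agrees with it near $Z$.
\end{prop}
\begin{proof}
As in the proof of Theorem~\ref{main}, each point lies in a smooth chart
$U$ on which $L=L_\eps$, where $\eps$ extends to the torus with
$\|\eps\|_0$ as small as we wish. Choose such charts $U_i$ and compact
sets $K_i\subset\mathrm{int}\,K_i'\subset K_i'\subset U_i$, so that the
$K_i$ cover $M$ and the $K_i'$ are locally finite.

Suppose that we have an atlas on an open set $W$ containing
$Z'=Z\cup K_1\cup\dots\cup K_{i-1}$. Let $W'$ be a relatively compact open
neighbourhood of $Z'\cap K_i'$ in $W\cap U_i$. Let $\Psi$ be given by
Lemma~\ref{approx} for $W'\subset W\cap U_i$, and extend it by the identity
to the torus. Then $\Psi(L_\eps)=L_{\tilde\eps}$. By
Proposition~\ref{spaces} (i), $\|\tilde\eps\|_0$ is bounded by a constant
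times the sum of $\|\eps\|_0$ and the distance from $\Psi$ to the identity.
We may therefore apply Proposition~\ref{fix} to $\tilde\eps$, obtaining
$\Phi$. By Theorem~\ref{regularity}, $\JJ$ is analytic in the chart
$\Phi\Psi$ on $U_i$.

On $U_i$ the section $\tilde\eps$ is of class $\Ss$, and on the image of
$W'$ it is analytic. By Proposition~\ref{fix}, the same is true of $\Phi$.
Hence $\Phi\Psi$ is a chart of class $\Ss$ which is compatible with the
atlas over $W'$. We restrict the old atlas to $(W\setminus K_i')\cup W'$
and adjoin the chart $\Phi\Psi$ on $\mathrm{int}\,K_i'$. This gives an
atlas near $Z'\cup K_i$, agreeing with the old one near $Z'$ and outside
$K_i'$. Since the $K_i'$ are locally finite, the process stabilizes near
each point.
\end{proof}

\subsection{Uniqueness}

Two analytic atlases $\Aa_0,\Aa_1$ on $M$ may be joined as follows. Give
$N=M\times\RR^2$ the product of $\JJ$ with the symplectic structure
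$\omega=da\wedge db$. By Proposition~\ref{extend}, $N$ has an analytic
atlas $\Aa$ which agrees with the product atlas $\Aa_j\times\RR^2$ near
$M\times\{a=j\}$, for $j=0,1$.

\begin{theorem}\label{unique}
The germ of $\sigma$ in Theorem~\ref{main} is unique up to holomorphic
Poisson isomorphism. It is therefore a complete local invariant of $\JJ$
under Courant isomorphisms of class $\XX_0$.
\end{theorem}
\begin{proof}
Two normal forms $\sigma_0,\sigma_1$ at $p$ give atlases $\Aa_0,\Aa_1$ on
a neighbourhood of $p$, which we take to be $M$. Consider the path
$\gamma(\tau)=(p,\tau,0)$ in $(N,\Aa)$. It is $C^1$, it is tangent to the
image of $P$, and the type along it is constantly $k$.
Theorem~\ref{analdar} attaches to each $\gamma(\tau)$ an isomorphism class
of Poisson germs, which is that of $\sigma_j$ for $\tau=j$.

Take an analytic normal form $(x,z,\sigma)$ centred at $\gamma(\tau_0)$.
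The points of type $k$ are those with $\sigma(z)=0$, and at these points
$dz$ annihilates the image of $P$. Hence $z\circ\gamma$ vanishes near
$\tau_0$. The class of the germ is thus locally constant along $\gamma$,
and so $\sigma_0\cong\sigma_1$.
\end{proof}

\begin{theorem}\label{anal}
Every integrable generalized complex manifold of class $\XX_0$ or $C^s$,
$0<s\leq\infty$, is isomorphic to a real analytic one by a Courant
isomorphism of the same class. Two real analytic generalized complex
manifolds which are related by a Courant isomorphism of class $\XX_0$ are
analytically isomorphic.
\end{theorem}
\begin{proof}
The first statement is Proposition~\ref{extend} with $Z$ empty. For the
second, the isomorphism gives two atlases $\Aa_0,\Aa_1$ on one manifold
$M$, and we form $(N,\Aa)$ as above. Choose $\Aa$-analytic functions
$a',b'$ close to $a,b$ in the fine $C^1$ topology, and put
\[
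S_j=\{a'=j,\ b'=0\},\qquad h=\frac{b'}{da'(P\,db')} .
\]
The denominator is close to $\pm1$, so $h$ is analytic. The section
$\JJ dh$ is a Hamiltonian symmetry of $\JJ$~\cite[\S3.3]{Gu}, with anchor
$P\,dh$. Along $\{b'=0\}$, this vector field is tangent to $\{b'=0\}$ and
increases $a'$ at unit speed. It is also close to $\del/\del a$ in the
fine $C^0$ topology there, so it is complete on that hypersurface. The
time-1 flow of $\JJ dh$ thus carries $S_0$ onto $S_1$, and gives an
analytic isomorphism between the pullbacks of the $+i$-eigenbundle to
these submanifolds.

If the approximation is fine enough, $S_j$ lies in the region where
$\Aa=\Aa_j\times\RR^2$. It is then the graph of an $\Aa_j$-analytic map
$g=(g^1,g^2):M\to\RR^2$, close to the constant $(j,0)$ in the fine $C^1$
topology. Identifying $S_j$ with $(M,\Aa_j)$, the pullback Dirac structure
is
\[
e^{-ig^*\omega}L=e^{d\alpha}L,\qquad \alpha=-i(g^1-j)\,dg^2 .
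\]
Both $\alpha$ and $d\alpha$ are small in the fine $C^0$ topology. Hence
every $e^{\tau d\alpha}L$, $0\le\tau\le1$, is transverse to its conjugate,
and the flow of the section~\eqref{realv} exists on all of $M$ up to time
$1$. By Lemma~\ref{moser}, the structure on $S_j$ is analytically
isomorphic to $(M,\Aa_j,\JJ)$. Composing the three isomorphisms completes
the proof.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Proposition~\ref{spaces}]
We regard functions on the torus as periodic functions, so that
$\osc_f(r)\leq\sup|f|$ is defined for all $r>0$. Note that
$\osc_f(r)\leq C\osc_f(r')$ for $r\leq r'\leq2r$.

(i) Completeness is clear. The algebra and composition properties follow
from
\begin{gather*}
\osc_{fg}\leq\sup|f|\,\osc_g+\sup|g|\,\osc_f,\\
\osc_{\Theta\circ f}\leq\mathrm{Lip}(\Theta)\,\osc_f,\qquad
\osc_{f\circ\varphi}(r)\leq C\osc_f(\Lambda r),
\end{gather*}
where $\Lambda$ is the bi-Lipschitz constant of $\varphi$. Let $f_{x,r}$ be
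the mean of $f$ on $B_r(x)$. Summing over dyadic radii gives
\begin{equation}\label{tele}
|f(y)-f_{x,r}|\leq C\int_0^{4r}\osc_f(\varrho)\,\frac{d\varrho}{\varrho}
\leq Cr^t\|f\|_t\qquad(|y-x|\leq r\leq1),
\end{equation}
so that $\XX_t\subset C^t$ for $t>0$. Since
$\osc_{\delta_hf}\leq\min(2\osc_f,\sup|\delta_hf|)$, dominated convergence
gives $\|\delta_hf\|_t\to0$. Mollifications therefore converge in $\XX_t$.

(ii) For smooth $f$, the function $\chi_r(f-f(0))$ has supremum $O(r)$ and
bounded Lipschitz constant, so its norm tends to $0$. By density, it
suffices to prove $\|\chi_r(f-f(0))\|_t\leq C\|f\|_t$ uniformly in $r$.
By~\eqref{tele}, we may truncate $f-f(0)$ at height $Cr^t\|f\|_t$ without
changing it on the support of $\chi_r$, and truncation does not increase
oscillation. Also
$\osc_{\chi_r}(\varrho)\leq C\min(\varrho/r,(r/\varrho)^{m/2})$, so
$\|\chi_r\|_t\leq Cr^{-t}$. The product inequality gives the bound.

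(iii) A multiplier $A$ of degree $0$ is bounded on $L^2$, and away from
the origin its kernel has gradient $O(|x|^{-m-1})$. Let $f$ be smooth and
$r$ small. Split $f-f_{x,2r}=f_1+f_2$, with $f_1$ supported in $B_{2r}(x)$
and $f_2$ outside. The $L^2$ bound shows that $Af_1$ has mean square
oscillation at most $C\osc_f(2r)$ on $B_r(x)$. The kernel bound, applied
on dyadic annuli, shows that $Af_2$ varies on $B_r(x)$ by at most
$C\sum_{j\geq1}2^{-j}\osc_f(2^jr)$. Hence
\[
\osc_{Af}(r)\leq Cr\int_r^\infty\osc_f(\varrho)\,\frac{d\varrho}{\varrho^2}.
\]
For $r$ bounded below, the $L^2$ bound gives $\osc_{Af}(r)\le C\sup|f|$.
Integrating against $r^{-1-t}dr$ and using $t<1$, we bound the integral in
$\|Af\|_t$ by $C\|f\|_t$. The supremum of $Af$ is then controlled
by~\eqref{tele} and the $L^2$ bound, and we conclude by density. If $A$
has degree $-1$, then $Af$ has mean zero and $\nabla Af\in\XX_t$, so
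$Af\in\XX_t^1$.
\end{proof}

Finally we record the interior regularity used in part~\ref{gauge}. It is
a consequence of three classical results on elliptic
systems~\cite[Ch.~6]{Mo}: the $W^{1,p}$ estimate for linear systems in
divergence form with continuous coefficients, the Schauder estimate for
such systems with H\"older coefficients, and the analyticity of smooth
solutions of analytic elliptic systems.

\begin{prop}\label{classical}
Let $u$ be a $C^1$ weak solution of $\sum\del_jG^j(a(x),u,Du)=0$, where $G$
is analytic and $\del G/\del(Du)$ is strongly elliptic along $u$, in the
sense of Legendre--Hadamard. If $a$ is of class $C^s$, with
$0<s\leq\infty$ or $s=\omega$, then $u$ is of class $C^{s+1}$.
\end{prop}
\begin{proof}
All norms are taken on interior balls. For small $h$, the difference
$\delta_hu$ solves a linear strongly elliptic system
\[
\mathrm{div}\,(A_hD\delta_hu+B_h\delta_ha+C_h\delta_hu)=0,
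\]
whose coefficients are equicontinuous. For $0<\alpha<\min(s,1)$, the
$W^{1,p}$ estimate gives $\|\delta_hDu\|_{L^p}\leq C|h|^\alpha$ for all
$p<\infty$. Hence $Du$ is H\"older continuous.

Suppose that $Du\in C^\tau$ for a noninteger $\tau<s$. Then the
coefficients are bounded in $C^\tau$. For $0<\theta<1$ with
$\tau+\theta\leq s$, the Schauder estimate gives
\[
\|\delta_hDu\|_{C^\tau}\leq
C(\|\delta_ha\|_{C^\tau}+\|\delta_hu\|_{C^\tau})\leq C|h|^\theta ,
\]
which means that $Du\in C^{\tau+\theta}$. Finitely many such steps reach
any finite $s$, and the case $s=\infty$ follows. For $s=\omega$, the
solution is smooth and therefore analytic.
\end{proof}

\end{document}
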